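\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\K}{{\mathbb K}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\mexp}{{\mathbf e}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
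\newcommand{\WF}{\operatorname{WF}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{Tr}}

\title[Local integrability via a maximum principle]
{Local integrability on reductive groups via a maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cluckers, Gordon and Halupczok used motivic integration to show that, in large positive characteristic, Fourier transforms of orbital integrals on a reductive Lie algebra are locally integrable, and locally bounded after multiplication by the square root of the discriminant. We give a short direct proof, valid when the characteristic is zero or exceeds the semisimple rank by at least two. It rests on a mean value property of the Fourier coefficients of an invariant distribution on a lattice. No local character expansion, Shalika germs, or finiteness of nilpotent orbits is used. The argument also covers the Fourier transforms of all invariant distributions with support bounded modulo conjugation, and characters of representations, with no hypothesis on the exponential map.
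\end{abstract}

\maketitle

\section{Introduction}

This paper gives a direct proof of the theorem of Cluckers, Gordon and Halupczok \cite{CGH} that Harish-Chandra's local integrability results remain true over local fields of large positive characteristic. The method is to bound the Fourier coefficients of an invariant distribution by one explicit positive measure. It works in characteristic zero as well, and relies only on the structure theory of reductive groups.

Two approaches to general groups in positive characteristic are available. The proof in \cite{CGH} starts from Harish-Chandra's theorem in characteristic zero \cite{HC}, shows that the functions involved are motivic, and applies a transfer principle. It gives no explicit bound on the characteristic. The second approach, which is the closest to ours and the simplest we know of, is due to Tsai \cite{Ts}. He treats characters and nilpotent orbital integrals when the characteristic does not divide the order of the Weyl group. His deduction is very short, but it takes as hypotheses the local character expansions near all semisimple elements, both on the group and on the Lie algebra. Such expansions are substantial theorems in their own right; see \cite{HC}, \cite{DB}, \cite{AK}. The deduction also uses Shalika germs and their homogeneity, the Weyl integration formula, the finiteness of the sets of nilpotent orbits and of conjugacy classes of maximal tori, and the convergence of nilpotent orbital integrals.

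We keep the outline that Tsai's proof shares with Harish-Chandra's: descend to centralizers away from the nilpotent cone, and approach the cone by scaling. All the inputs just listed are replaced by a single inequality, Proposition \ref{prop:max}, which is our main technical result. Restrict an invariant distribution to a suitable lattice. Each of its Fourier coefficients at a large, nearly nilpotent frequency is an \emph{average} of coefficients at smaller frequencies, with weights that do not depend on the distribution. So there is a maximum principle, and the coefficients are dominated by any positive invariant measure whose support is the nilpotent cone. One such measure is obtained by averaging Haar measure on the nilradical of a minimal parabolic, and its rate of growth is evident. This rate gives the bound by the discriminant, the integrability, and the absence of a singular part, each in a few lines (\S\ref{sub:main}).

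The averaging identity is a form of the reduction step in the proof of Howe's finiteness theorem; see \cite{Ho}, \cite{HC}, \cite{Ko}, and \cite{Wi} for positive characteristic. What we have not seen elsewhere is the use of its positivity to compare distributions, and the resulting proof of integrability. For descent we use Heifetz's wave front sets \cite{He}; the one property we need is proved in Appendix \ref{app:wf}.

For $\mathrm{GL}_n$ our condition reads $p>n$, which is the range treated by Rodier \cite{Ro}. We say nothing about smaller characteristics. For these, see the discussion in \cite{AGKS}, and the theorem of \cite{AAGKS} on cuspidal representations of $\mathrm{GL}_n$.

\section{Results}

\subsection{Notation}
Let $\K$ be a non-Archimedean local field with ring of integers $\fo$, uniformizer $\varpi$, and $|\varpi|=q^{-1}$, where $q$ is the order of the residue field. Let $\bG$ be a connected reductive $\K$-group. We write $G=\bG(\K)$, and $\fg$ for the $\K$-points of the Lie algebra; likewise for other groups. The adjoint action is written $gY$, and $\cN\subset\fg$ is the nilpotent cone. Put $d=\dim\bG$, and let $N$ be the number of positive absolute roots, so that $d-2N$ is the rank of $\bG$.

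Let $M_\bG$ be the absolute semisimple rank of $\bG$ plus one. This number depends only on the absolute root datum. We assume throughout that
\begin{equation}\label{eq:p}
\operatorname{char}\K=0\qquad\text{or}\qquad \operatorname{char}\K>M_\bG .
\end{equation}
This condition passes to the derived group and to connected centralizers of semisimple elements.

Fix any non-trivial additive character $\Lambda$ of $\K$ and any non-degenerate invariant symmetric bilinear form $\langle\,,\rangle$ on $\fg$. Put $\Lambda_Z(Y)=\Lambda(\langle Z,Y\rangle)$. A distribution is a linear functional on $C_c^\infty$, and locally integrable functions are regarded as distributions by means of Haar measures. The Fourier transform is given by $\hat f(Z)=\int_\fg f\Lambda_Z$ and $\widehat T(f)=T(\hat f)$.

The discriminant $D=D_G$ is the coefficient of $t^{d-2N}$ in $\det(t-\ad Y)$ for $Y\in\fg$, and in $\det(t+1-\Ad x)$ for $x\in G$. An element is \emph{regular} if $D$ does not vanish at it; the other elements form a null set. Adapting the terminology of \cite{Ko} and \cite{CGH}, we call a distribution on an open subset of $\fg$ or $G$ \emph{nice at a point} if, on some neighbourhood of that point, it is given by a function $F$ such that
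\begin{itemize}
\item $F$ is integrable;
\item on the regular set, $F$ is locally constant and $|D|^{1/2}F$ is bounded.
\end{itemize}
We call it \emph{nice} if it is nice at every point. Note that $F$ must represent the distribution on all test functions, including those whose support meets the singular set. The values of $F$ at regular points are determined by the distribution, and we use the same letter for both.

\subsection{The statements}
For $X\in\fg$, let $\Phi_X$ be integration against an invariant measure on the orbit of $X$. Under \eqref{eq:p} this is a distribution, by \cite{RR} and \cite[\S8]{Mc}. We need this fact only to state the first theorem, which contains \cite[Theorem 2.1]{CGH}.

\begin{thm}\label{thm:orb}
Assume \eqref{eq:p}. For every $X\in\fg$, the distribution $\widehat\Phi_X$ is nice on $\fg$.
\end{thm}

Theorem \ref{thm:orb} is proved in \S\ref{sub:orb}. The next statement is \cite[Theorem 2.2]{CGH} without its hypothesis on a mock exponential map. It is proved in \S\ref{sub:char}.

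\begin{thm}\label{thm:char}
Assume \eqref{eq:p}. For every finitely generated admissible representation $\pi$ of $G$, the character $\Theta_\pi(f)=\tr\pi(f)$ is nice on $G$.
\end{thm}

\begin{rem}
In \cite{CGH}, characters are defined for irreducible admissible representations. Some finiteness beyond admissibility is necessary: the smooth regular representation of a compact $G$ has a delta distribution as its character.
\end{rem}

Theorem \ref{thm:orb} is a special case of the following result, which is obtained in \cite{CGH} near the origin.

\begin{thm}\label{thm:general}
Assume \eqref{eq:p}. Let $T$ be an invariant distribution on $\fg$ whose support lies in the closure of the union of the conjugates of a compact set. Then $\widehat T$ is nice on all of $\fg$.
\end{thm}

The proofs occupy \S\ref{sec:max} and \S\ref{sec:int}. Appendix \ref{app:str} states the structural facts we quote, labelled (A1)--(A5). Appendix \ref{app:wf} defines the asymptotic cone $E_\infty$ of a set $E$, the pull-back $\phi^*\theta$ of a distribution, and the wave front set $\WF_x(\theta)$.

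\section{A maximum principle for invariant distributions}\label{sec:max}

\subsection{A lattice and a measure}
Fix $\bS$, $\bP$, $\fn$, $K$ and the lattice $L$ as in (A4). Let
$L^\perp=\{Z\in\fg\mid \Lambda_Z|_L=1\}$, and let $\|\cdot\|$ be the norm on $\fg$ with values in $q^\Z\cup\{0\}$ whose unit ball is $L^\perp$.

\begin{lem}\label{lem:g}
Let $X\in\cN$. Then $X\in K\fn$, and there is $g\in G$ such that $\|gX\|\le q^{-1}\|X\|$ and $gY\in L$ for every $Y\in L$ with $[Y,X]=0$.
\end{lem}

\begin{proof}
Take $\lambda$ as in (A3). Write $\lambda=h\lambda_0h^{-1}$, where $h\in G$ and $\lambda_0$ is a cocharacter of $\bS$ with $\bP\subset\bP(\lambda_0)$. Write $h\in kP$ with $k\in K$. The cocharacter $\lambda_1=k\lambda_0k^{-1}$ has the same spaces $\fg_{\ge0}$ and $\fg_{>0}$ as $\lambda$. In particular $X\in\fg_{>0}\subset k\fn$. The lattice $L$ is the sum of its intersections with the weight spaces of $\lambda_1$, and by duality so is $L^\perp$. Since the centralizer of $X$ lies in $\fg_{\ge0}$, we can take $g=\lambda_1(\varpi)$.
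\end{proof}

Define a positive Radon measure on $\fg$ by
$$\nu(f)=\int_K\int_\fn f(kZ)\,dZ\,dk .$$
It is $G$-invariant, because $g\mapsto\int_\fn f(gZ)\,dZ$ is a density on $G/P$ and $\nu(f)$ is its integral. Its support is $K\fn=\cN$. Since $\dim\fn\le N$, every compact set $E$ satisfies
\begin{equation}\label{eq:nu}
\nu(\varpi^{-n}E)=q^{n\dim\fn}\,\nu(E)\le q^{nN}\nu(E)\qquad(n\ge0).
\end{equation}

\subsection{The mean value property}
For a distribution $\theta$ on $\fg$, put
$$u_\theta(Z)=\theta(\one_L\Lambda_Z).$$
This is a function on $\fg/L^\perp$, and it determines the restriction of $\theta$ to $L$. Since $\nu$ is even, $u_{\hat\nu}(Z)$ is a positive constant times $\nu(Z+L^\perp)$.

\begin{lem}\label{lem:mean}
There is $R>1$ such that the cone
$$\Gamma=\{Z\in\fg\mid \dist(Z,\cN)\le \|Z\|/R\}$$
has the following property. For each $Z\in\Gamma$ with $\|Z\|>R$ there is $g\in G$ such that all points of $g(Z+L^\perp)$ have norm less than $\|Z\|$, and
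\begin{equation}\label{eq:mean}
u_\theta(Z)=\int_{L^\perp}u_\theta\bigl(g(Z+W)\bigr)\,dW
\end{equation}
for every invariant distribution $\theta$ on $\fg$. Here $dW$ is the Haar measure of mass one.
\end{lem}

\begin{proof}
The nilpotent elements of norm one form a compact set. So it suffices to fix one of them, $X$, and to show that the element $g$ of Lemma \ref{lem:g} works for all $Z=X'/t$ with $X'\in\fg$ close to $X$ and $t\in\K^\times$ close to $0$. The assertion about norms holds because $\|g(X'+tW)\|<1=\|X'\|$ for such $X'$, $t$ and all $W\in L^\perp$.

Let $Y_0$ lie in the compact open set $V=L\setminus g^{-1}L$. Then $[Y_0,X]\ne0$ by the choice of $g$. Hence there is $A\in\fg$ with $\zeta:=\Lambda_X([A,Y_0])\neq1$. Let $h_t$ be an analytic curve in $G$ with $h_0=1$ and velocity $A$. As $(X',Y,t)\to(X,Y_0,0)$,
$$\langle Z,h_tY-Y\rangle=\bigl\langle X',t^{-1}(h_tY-Y)\bigr\rangle\longrightarrow\langle X,[A,Y_0]\rangle .$$
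So there is a coset $B=Y_0+\varpi^kL\subset V$ such that, for $(X',t)$ close to $(X,0)$, the element $h_t$ preserves $B$ and the function $f=\one_B\Lambda_Z$ satisfies $f(h_tY)=\zeta f(Y)$. Every invariant $\theta$ vanishes on such an $f$. Finitely many of these cosets partition $V$. Therefore $\theta(\one_V\Lambda_Z)=0$ for all $(X',t)$ in a neighbourhood of $(X,0)$ that does not depend on $\theta$. For these $Z$,
$$u_\theta(Z)=\theta(\one_{L\cap g^{-1}L}\,\Lambda_Z)=\theta(\one_{L}\one_{gL}\,\Lambda_{gZ}).$$
Substituting $\one_{gL}=\int_{L^\perp}\Lambda_{gW}\,dW$, which is a finite average on $L$, gives \eqref{eq:mean}.
\end{proof}

We fix $R$ and $\Gamma$. By the ultrametric inequality $\Gamma\setminus\{0\}$ is open. Since the unit sphere is compact, it follows that for any $E\subset\fg$,
\begin{equation}\label{eq:cone}
E_\infty\subset\Gamma\quad\Longrightarrow\quad E\setminus\Gamma\text{ is bounded.}
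\end{equation}

\begin{cor}\label{cor:omega}
There is an open and closed invariant neighbourhood $\Omega$ of $0$ in $\fg$ such that $\fo\Omega=\Omega$, $\bigcap_n\varpi^n\Omega=\cN$, and every element of $\Omega$ has a conjugate in $L$.
\end{cor}

\begin{proof}
In the notation of (A1), let $\Omega'$ be the set of $z+Y$, where $z\in\fz\cap L$, $Y\in\fg'$, and the characteristic polynomial of $\ad Y$ has coefficients in $\fo$. This set has all the required properties except possibly the last. In particular $\Omega'_\infty=\cN$. By \eqref{eq:cone} and Lemma \ref{lem:mean}, every sufficiently large element of $\Omega'$ has a conjugate of smaller norm. So all orbits in $\Omega'$ meet one bounded set, and we take $\Omega=\varpi^k\Omega'$ with $k$ large.
\end{proof}

\subsection{Comparison with $\nu$}
Let $\cE$ be the space of invariant distributions $\theta$ on $\fg$ with $\supp u_\theta\subset\Gamma+L^\perp$. Put $|\theta|_R=\max_{\|Z\|\le R}|u_\theta(Z)|$.

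\begin{prop}\label{prop:max}
There is a constant $C$ such that for all $\theta\in\cE$ and $Z\in\fg$,
$$|u_\theta(Z)|\le C\,|\theta|_R\;\nu(Z+L^\perp).$$
\end{prop}

\begin{proof}
Finitely many cosets of $L^\perp$ lie in the ball $\|Z\|\le R$. Those that meet $\cN$ have positive $\nu$-measure; let $1/C$ be the least of these measures.

There is nothing to prove unless $Z\in\Gamma+L^\perp$. If moreover $\|Z\|\le R$, then $Z\in\cN+L^\perp$ by the definition of $\Gamma$, and the inequality holds by the choice of $C$. If $\|Z\|>R$, then $Z\in\Gamma$. Applying \eqref{eq:mean} to $\theta$ and to $\hat\nu$, we obtain the inequality at $Z$ by averaging it over points of smaller norm. Induction on $\|Z\|$ completes the proof.
\end{proof}

\subsection{Dilations}
For $n\ge0$ define $\theta_n(f)=q^{nd}\,\theta\bigl(f(\varpi^{-n}\,\cdot)\bigr)$. If $\theta$ is a function, then $\theta_n(Y)=\theta(\varpi^nY)$. Expanding $q^{nd}\one_{\varpi^nL}$ in characters of $L$ gives
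\begin{equation}\label{eq:dil}
u_{\theta_n}(Z)=\sum_{W\in\varpi^{-n}L^\perp/L^\perp}u_\theta(\varpi^{-n}Z+W).
\end{equation}

\begin{prop}\label{prop:dil}
Let $\theta$ be an invariant distribution on $\fg$ with $\WF_0(\theta)\subset\cN$. There is $n_0$ such that:
\begin{enumerate}
\item $\supp u_{\theta_n}\subset\cN+L^\perp$ for all $n\ge n_0$;
\item there are finitely many $\vartheta_1,\dots,\vartheta_m\in\{\theta_n\mid n\ge n_0\}$ such that, for $n\ge n_0$,
\begin{equation}\label{eq:span}
\theta_n=\sum_{i=1}^m c_{n,i}\,\vartheta_i\quad\text{on } L\cup\Omega,\qquad\text{with } c_{n,i}=O(q^{nN}).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
The closed cones $(\supp u_{\theta_k})_\infty$ decrease to $\WF_0(\theta)$. By compactness of the unit sphere, one of them lies in $\Gamma$. For this $k$, \eqref{eq:cone} gives $\supp u_{\theta_k}\subset\Gamma\cup\varpi^{-l}L^\perp$ for some $l\ge0$. Put $n_0=k+l$. Then $\theta_{n_0}\in\cE$ by \eqref{eq:dil}. Now Proposition \ref{prop:max} for $\theta_{n_0}$, together with \eqref{eq:dil} and \eqref{eq:nu}, gives
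$$|u_{\theta_n}(Z)|\le C'\,\nu\bigl(\varpi^{n_0-n}(Z+L^\perp)\bigr)\le C'q^{nN}\,\nu(Z+L^\perp)\qquad(n\ge n_0).$$
This proves (1), and shows that $\theta_n\in\cE$ and $|\theta_n|_R=O(q^{nN})$.

By Proposition \ref{prop:max} again, the restriction to $L$ of an element $\vartheta\in\cE$ is determined by the finitely many values $u_\vartheta(Z)$ with $\|Z\|\le R$. So these restrictions form a finite-dimensional space, on which $|\cdot|_R$ is a norm. Choose the $\vartheta_i$ so that their restrictions form a basis of the span of the $\theta_n|_L$, $n\ge n_0$. Then \eqref{eq:span} holds on $L$, and by invariance on $\Omega$.
\end{proof}

\begin{cor}\label{cor:growth}
Let $T$ be an invariant distribution supported in $\varpi^{-k}\Omega$ for some $k$. Then
\begin{enumerate}
\item $\WF_Y(\widehat T)\subset\cN$ for every $Y\in\fg$;
\item $T\bigl(f(\varpi^n\,\cdot)\bigr)=O(q^{nN})$ as $n\to\infty$, for every $f\in C_c^\infty(\fg)$.
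\end{enumerate}
\end{cor}

\begin{proof}
For $\varphi\in C_c^\infty(\fg)$ we have $\widehat T(\varphi\Lambda_Z)=T\bigl(\hat\varphi(Z+\cdot)\bigr)$. This vanishes unless $Z\in\varpi^{-k}\Omega+\supp\hat\varphi$, and the asymptotic cone of that set is $\cN$. This proves (1).

For (2), write $f=\hat\varphi$. After replacing $f$ by some $f(\varpi^j\,\cdot)$, we may assume that $\supp\varphi\subset L$. Then $T\bigl(f(\varpi^n\,\cdot)\bigr)=(\widehat T)_n(\varphi)$, which is $O(q^{nN})$ by \eqref{eq:span}.
\end{proof}

\section{Local integrability}\label{sec:int}

\subsection{Descent}\label{sub:descent}
Let $Y\in\fg$, and let $s$ be its semisimple part, which is rational by (A2). Then $s$ lies in the closure of the orbit of $Y$: apply (A3) to $Y-s$ in the connected centralizer of $s$. The set of points at which an invariant distribution is nice is open and invariant. So \emph{niceness at $s$ implies niceness at $Y$}.

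The next lemma is Harish-Chandra's descent, keeping track of the wave front set.

\begin{lem}\label{lem:descent}
Let $\theta$ be an invariant distribution on an invariant open subset of $\fg$, and let $s$ be a semisimple point of this subset with $\WF_s(\theta)\subset\cN$. Let $\bM$ be the connected centralizer of $s$. There is an $M$-invariant distribution $\theta^M$ on an invariant open neighbourhood of $0$ in $\fm$ such that $\WF_0(\theta^M)\subset\cN\cap\fm$, and such that $\theta$ is nice at $s$ if $\theta^M$ is nice at $0$.
\end{lem}

\begin{proof}
For $Y\in\fm$ and $g\in G$, put $j(Y)=s+Y$ and $\kappa(g,Y)=g\,j(Y)$. By (A1), the differential of $\kappa$ at $(1,0)$ maps $\fg\times0$ onto $\fm^\perp$, and it is the inclusion on $0\times\fm$. So it is surjective. By equivariance there is an $M$-invariant open neighbourhood $U$ of $0$ in $\fm$ such that $\kappa$ is a submersion from $G\times U$ to the domain of $\theta$. The distribution $\kappa^*\theta$ is invariant under left translation by $G$. By the uniqueness of Haar measure,
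$$\kappa^*\theta=\pr_U^*\,\theta^M$$
for a unique distribution $\theta^M$ on $U$. It is $M$-invariant because $\kappa(gm^{-1},mY)=\kappa(g,Y)$.

Let $Z\in\WF_0(\theta^M)$. By Lemma \ref{lem:wf}, applied to $\pr_U$ and to $\kappa$, the covector $(0,Z)$ at $(1,0)$ equals $d\kappa^*Z'$ for some $Z'\in\WF_s(\theta)$. The first component says that $Z'$ is orthogonal to $\fm^\perp$, that is, $Z'\in\fm$. The second then says that $Z'=Z$. So $Z$ is nilpotent.

Finally, $D_G(j(Y))=\pm\det(\ad j(Y)|_{\fm^\perp})\,D_M(Y)$. Hence, for some $c>0$,
\begin{equation}\label{eq:D}
|D_G(j(Y))|=c\,|D_M(Y)|\qquad\text{for $Y$ near }0.
\end{equation}
Suppose $\theta^M$ is nice at $0$. Then near $(1,0)$ the distribution $\kappa^*\theta$ is an integrable function. Over the regular set of $\fg$ this function is locally constant and is $O(|D_G\circ\kappa|^{-1/2})$. In suitable coordinates, $\kappa$ is a projection $B\times B'\to B'$ of compact balls, and $\theta$ is recovered from $\kappa^*\theta$ by averaging over $B$. Averaging preserves these three properties, so $\theta$ is nice at $s$.
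\end{proof}

\subsection{Distributions with nilpotent wave front set}\label{sub:main}

\begin{thm}\label{thm:wf}
Let $\theta$ be an invariant distribution on an invariant open subset of $\fg$, and let $s$ be a semisimple point of this subset with $\WF_s(\theta)\subset\cN$. Then $\theta$ is nice at $s$.
\end{thm}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. If $s$ is not central, Lemma \ref{lem:descent} and the induction hypothesis give the result. If $s$ is central, we translate it to $0$. By Corollary \ref{cor:omega}, the domain of $\theta$ then contains some $\varpi^k\Omega$. After multiplying by the characteristic function of this set, we may assume that $\theta$ is defined on all of $\fg$. After replacing $\theta$ by a dilate, we may assume that $n_0=0$ in Proposition \ref{prop:dil}.

Suppose first that $\fz\ne0$. Since $\supp u_\theta\subset\cN+L^\perp$ and $\fz$ is orthogonal to $\cN$, the restriction $\theta|_L$ is invariant under translation by $\fz\cap L$. So near $0$ it is the pull-back, under $\fg\to\fg'$, of a multiple of the invariant distribution $f\mapsto\theta(\one_{\fz\cap L}\otimes f)$ on $\fg'$. Lemma \ref{lem:wf} and the induction hypothesis for the derived group finish this case.

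Now suppose that $\fz=0$. By Proposition \ref{prop:dil}(1), each $\theta_n$ has nilpotent wave front set at every point of $L$, hence at every point of $\Omega$. By the non-central case it is nice at every non-zero semisimple point of $\Omega$. As $\Omega$ is closed and invariant, the opening remark of \S\ref{sub:descent} shows that each $\theta_n$ is nice on
$$\Omega\setminus\cN=\bigsqcup_{n\ge0}\varpi^n\Sigma,\qquad\text{where }\Sigma=\Omega\setminus\varpi\Omega .$$
The set $\Sigma$ is open, closed and invariant. Therefore $\Psi=\one_\Sigma\sum_i|\vartheta_i|$ is an invariant, locally integrable function on $\fg$. By \eqref{eq:span}, there is a constant $C_1$ such that
\begin{equation}\label{eq:shell}
|\theta(\varpi^nY)|\le C_1\,q^{nN}\,\Psi(Y)\qquad\text{for all regular }Y\in\Sigma\text{ and }n\ge0 .
\end{equation}

\emph{Boundedness.} The invariant function $|D|^{1/2}\Psi$ is bounded on the compact set $\Sigma\cap L$, hence on $\Sigma$. Since $|D(\varpi^nY)|^{1/2}=q^{-nN}|D(Y)|^{1/2}$, it follows from \eqref{eq:shell} that $|D|^{1/2}\theta$ is bounded on the regular elements of $\Omega$.

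\emph{Integrability.} Let $f\in C_c^\infty(\Omega)$. By \eqref{eq:shell} and Corollary \ref{cor:growth}(2) with $T=\Psi$,
$$\int_{\varpi^n\Sigma}|f\theta|\le C_1\,q^{-nd}q^{nN}\int_\fg|f(\varpi^nY)|\,\Psi(Y)\,dY=O\bigl(q^{-n(d-2N)}\bigr).$$
The rank $d-2N$ is positive, so the sum over $n$ converges.

\emph{No singular part.} By \eqref{eq:span} and Corollary \ref{cor:growth}(2) with $T=\one_\Omega\vartheta_i$,
$$\theta(\one_{\varpi^n\Omega}f)=q^{-nd}\sum_i c_{n,i}\,\vartheta_i\bigl(\one_\Omega\, f(\varpi^n\,\cdot)\bigr)=O\bigl(q^{-n(d-2N)}\bigr).$$
Letting $n\to\infty$ in the identity
$$\theta(f)=\theta(\one_{\varpi^n\Omega}f)+\sum_{k=0}^{n-1}\int_{\varpi^k\Sigma}f\theta,$$
we get $\theta(f)=\int_{\Omega\setminus\cN}f\theta$. Thus $\theta$ is nice at $0$.
\end{proof}

\subsection{Fourier transforms of orbital integrals}\label{sub:orb}

\subsubsection*{Proof of Theorems \ref{thm:orb} and \ref{thm:general}}
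Every compact set lies in one of the closed invariant sets $\varpi^{-k}\Omega$. Hence so does the support of $T$. By Corollary \ref{cor:growth}(1) and Theorem \ref{thm:wf}, the distribution $\widehat T$ is nice at every semisimple point. By \S\ref{sub:descent} it is nice everywhere. Theorem \ref{thm:orb} is the case $T=\Phi_X$. \qed

\smallskip
The restriction \eqref{eq:p} has entered this proof only through (A1)--(A3), applied to $\bG$ and to the subgroups met in the induction.

\subsection{Harish-Chandra characters}\label{sub:char}
To apply Theorem \ref{thm:wf} on the group, we need an equivariant chart and the nilpotence of the wave front set of a character. The chart comes from the logarithm of Bardsley and Richardson \cite{BR}; compare \cite[Appendix C]{BKV}.

\begin{lem}\label{lem:exp}
\begin{enumerate}
\item There is an equivariant analytic map $\mexp$ from an invariant open neighbourhood of $0$ in $\fg$ to $G$ such that $\mexp(0)=1$, $d\mexp_0=\mathrm{id}$, and $|D(\mexp(Y))|=|D(Y)|$ for $Y$ near $0$.
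\item The closure of every unipotent conjugacy class in $G$ contains $1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $\ell\colon\bG_1\to\fg$ as in (A5). Near $0$, let $\mexp$ be the local inverse of $\ell$ followed by $G_1\to G$. Embed $G$ in a matrix algebra, and expand $\mexp=\sum_k\mexp_k$ in homogeneous polynomials. For each $g\in G$ we have $\mexp(gY)=g\,\mexp(Y)g^{-1}$ near $0$, so each $\mexp_k$ is equivariant. The series converges on a small lattice. It therefore converges on all conjugates of that lattice, and defines an equivariant map on their union.

Let $J(Y)\in\operatorname{End}(\fg)$ be $d\mexp_Y$ followed by right translation to the identity. Differentiating the equivariance relation in $g$ gives
$$\Ad(\mexp(Y))-1=J(Y)\circ\ad Y .$$
Suppose $Y$ is regular, so that its connected centralizer is a maximal torus $\bT$. Then $J(Y)$ commutes with $\bT(\K)$, and so preserves $\ft$. For $Y$ near $0$ the eigenvalues of $J(Y)$ are units. Taking determinants on $\fg/\ft$ gives $|D(\mexp(Y))|=|D(Y)|$. By continuity this holds for all $Y$ near $0$.

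(2) Let $u\in G$ be unipotent. The fibre of $\bG_1\to\bG$ over $u$ is \'etale and contains exactly one unipotent element, which is therefore rational. So we may assume $\bG=\bG_1$. The Zariski closure of a geometric unipotent class contains $1$; hence $X=\ell(u)$ is nilpotent. Take $\lambda$ as in (A3). Since $u$ centralizes $X$, the limit $u_0=\lim_{t\to0}\lambda(t)u\lambda(t)^{-1}$ exists. It is unipotent, and $\ell(u_0)=0$. The Zariski closure of the geometric class of $u_0$ is then a connected subset of $\ell^{-1}(0)$ containing $1$. But $1$ is isolated in $\ell^{-1}(0)$, so $u_0=1$.
\end{proof}

We identify the tangent and cotangent spaces of $G$ with $\fg$ by left translation. The next lemma is well known in characteristic zero; see \cite{He}, \cite{Pr}. The use of the Cartan decomposition in its proof is borrowed from \cite{HCsub}.

\begin{lem}\label{lem:char}
If $\pi$ is admissible and finitely generated, then $\WF_x(\Theta_\pi)\subset\cN$ for every $x\in G$.
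\end{lem}

\begin{proof}
Write $G=\omega S^+\omega$ as in (A4). The translates by $\omega$ of a finite set of generators of $\pi$ are all fixed by one open subgroup $K_1$. For $a\in S^+$, conjugation by $a^{-1}$ does not expand $P$. So there is a neighbourhood $P_1$ of $1$ in $P$ with $a^{-1}P_1a\subset K_1$ for all $a\in S^+$. Consequently $\pi$ is spanned by vectors each of which is fixed by $cP_1c^{-1}$ for some $c\in\omega$.

Let $Z_0\in\fg\setminus\cN$, and let $\log$ be the local inverse of $\mexp$. Fix $c_0\in\omega$. The orthogonal complement of $c_0\fp$ is $c_0\fn\subset\cN$, so there is $A\in\fp$ with $\zeta:=\Lambda_{Z_0}(c_0A)\ne1$. Let $h_t$ be an analytic curve in $P_1$ with $h_0=1$ and velocity $A$. As in Lemma \ref{lem:mean}, continuity of the difference quotient gives
$$\Lambda_{Z/t}\bigl(\log(y\,ch_tc^{-1})-\log y\bigr)=\zeta$$
for $(y,c,Z,t)$ close to $(1,c_0,Z_0,0)$ with $t\ne0$.

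Cover $\omega$ by finitely many of the resulting neighbourhoods of the points $c_0$. We obtain a compact open subgroup $K_2$ such that, for $Z$ close to $Z_0$ and $t\neq0$ small, the function $f=\one_{K_2}\cdot(\Lambda_{Z/t}\circ\log)$ has the following property: for every $c\in\omega$, right translation by some element of $cP_1c^{-1}$ multiplies $f$ by a scalar other than $1$. Then $\pi(f)$ kills all our spanning vectors. Hence
$$\Theta_\pi\bigl(f(x^{-1}\,\cdot)\bigr)=\tr\bigl(\pi(x)\pi(f)\bigr)=0$$
for all such $Z$ and $t$, which shows that $Z_0\notin\WF_x(\Theta_\pi)$.
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:char}}
Let $x=su$ be the Jordan decomposition of $x\in G$, and let $\bM$ be the connected centralizer of $s$. By (A2) and Lemma \ref{lem:exp}(2) for $\bM$, the element $s$ lies in the closure of the conjugacy class of $x$. So it suffices to prove that $\Theta_\pi$ is nice at $s$.

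Take $\mexp$ from Lemma \ref{lem:exp} for $\bM$. Put $j(Y)=s\,\mexp(Y)$ and $\kappa(g,Y)=g\,j(Y)g^{-1}$. The proof of Lemma \ref{lem:descent} used three properties of these maps, and all three still hold. First, $j$ is $M$-equivariant. Second, the differential $(A,Y)\mapsto(\Ad s^{-1}-1)A+Y$ of $\kappa$ at $(1,0)$ maps $\fg\times0$ onto $\fm^\perp$ and is the inclusion on $0\times\fm$. Third, \eqref{eq:D} follows from Lemma \ref{lem:exp}(1) and the identity
$$D_G(sm)=\det\bigl(1-\Ad(sm)|_{\fm^\perp}\bigr)\,D_M(m)\qquad(m\in M).$$
By Lemma \ref{lem:char}, that proof therefore yields an invariant distribution $\theta^M$ near $0$ in $\fm$, with nilpotent wave front set at $0$, whose niceness at $0$ implies that of $\Theta_\pi$ at $s$. Theorem \ref{thm:wf} for $\bM$ completes the proof. \qed

\appendix

\section{Reductive groups: classical results}\label{app:str}

Under \eqref{eq:p} the characteristic is zero or very good for $\bG$. Let $\bG_1$ be the product of the maximal central torus of $\bG$ and the simply connected cover of its derived group. The central isogeny $\bG_1\to\bG$ is \'etale, and $\bG$ is standard in the sense of \cite[\S2.2]{Mc}. We use the following facts.

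\begin{itemize}
\item[(A1)] The Lie algebra $\fg$ has a non-degenerate invariant symmetric form. For any such form, $\fg=\fz\oplus\fg'$ orthogonally, where $\fz$ is the centre and $\fg'$ is the Lie algebra of the derived group. The cone $\cN$ consists of the $Y\in\fg'$ with $\ad Y$ nilpotent.

If $s$ is a semisimple element of $\fg$ or $G$, its connected centralizer $\bM$ is a reductive $\K$-group of the same rank as $\bG$. The kernel and the image of $\ad s$, respectively of $\Ad s-1$, are $\fm$ and $\fm^\perp$, and $\fg=\fm\oplus\fm^\perp$. The nilpotent cone of $\fm$ is $\cN\cap\fm$. See \cite[\S2]{Mc}, \cite[\S\S9.1, 13.19]{Bo}, \cite[II.4.1]{SS}.

\item[(A2)] The Jordan components of an element of $\fg$ or $G$ are $\K$-rational \cite[Proposition 48]{Mc}. In the group case, both lie in the connected centralizer of the semisimple one \cite[\S11.12]{Bo}.

\item[(A3)] For a cocharacter $\lambda$, let $\fg_{\ge0}$ and $\fg_{>0}$ be the sums of its non-negative and positive weight spaces. Let $\bP(\lambda)$ be the parabolic subgroup of those $x$ for which $\lim_{t\to0}\lambda(t)x\lambda(t)^{-1}$ exists. For every $X\in\cN$ there is a $\K$-cocharacter $\lambda$ such that $X\in\fg_{>0}$, the centralizer of $X$ in $\bG$ lies in $\bP(\lambda)$, and its centralizer in $\fg$ lies in $\fg_{\ge0}$. One takes a cocharacter associated with $X$; see \cite[Proposition 5, Theorem 26]{Mc} and \cite[\S\S5.8--5.9]{Ja}. In characteristic zero this follows from the Jacobson--Morozov theorem.

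\item[(A4)] Let $\bS$ be a maximal split torus, and $\bP\supset\bS$ a minimal parabolic $\K$-subgroup. Let $\fn$ be the Lie algebra of its unipotent radical. There are a compact open subgroup $K$ with $G=KP$, and a $K$-stable $\fo$-lattice $L\subset\fg$ that is the sum of its intersections with the weight spaces of $\bS$. One takes the stabilizer of a special point $x$ in the apartment of $\bS$ in the enlarged building, and the parahoric lattice $\fg_{x,0}$.

Let $S^+$ be the set of $a\in S$ with $|\alpha(a)|\ge1$ for all weights $\alpha$ of $\bS$ in $\fn$. By the Cartan decomposition, $G=\omega S^+\omega$ for some compact set $\omega$. See \cite[\S\S3.3--3.5]{Ti}.

\item[(A5)] (Used only for characters.) There is an equivariant $\K$-morphism $\ell$ from $\bG_1$ to its Lie algebra with $\ell(1)=0$ and $d\ell_1=\mathrm{id}$; cf.\ \cite[\S9.3]{BR}. Indeed, over $\overline\K$ each simple factor has a representation $\rho$ with non-degenerate trace form \cite[I.5.3]{SS}; for $\mathrm{SL}_n$ the standard one will do, as $n$ is invertible. One projects $\rho(x)-1$ orthogonally to the Lie algebra. On a factor $\mathbb G_m$ one takes $x-1$. The conditions on $\ell$ are linear equations with coefficients in $\K$, so they also have a solution over $\K$.
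\end{itemize}

\section{Wave front sets}\label{app:wf}

The notions here are those of \cite{He}. We give the proof of Lemma \ref{lem:wf} to make clear that it holds in every characteristic.

\subsection{Definitions}
Let $E$ be a subset of a finite-dimensional $\K$-vector space. Its \emph{asymptotic cone} $E_\infty$ is the set of all limits $\lim_j t_j\xi_j$, where $\xi_j\in E$, $t_j\in\K^\times$ and $t_j\to0$. It is a closed cone. It does not change if $E$ is dilated, or replaced by $E+E'$ with $E'$ bounded and non-empty.

Let $\theta$ be a distribution on an open subset of a vector space $V$. For $\xi\in V^*$ put $\Lambda_\xi=\Lambda\circ\xi$. For a compact open subset $B$ of the domain, put
$$E(\theta,B)=\{\xi\in V^*\mid\theta(\one_B\Lambda_\xi)\ne0\}.$$
Suppose $B'\subset B$ is a union of balls of radius $r$. On $B$, the function $\one_{B'}$ is a finite combination of characters $\Lambda_\xi$ with $\|\xi\|=O(1/r)$. Hence
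\begin{equation}\label{eq:loc}
\text{every point of $E(\theta,B')$ is within $O(1/r)$ of $E(\theta,B)$,}
\end{equation}
with a constant depending only on $\Lambda$ and the norms. In particular $E(\theta,B')_\infty\subset E(\theta,B)_\infty$. The \emph{wave front set} of $\theta$ at $x$ is
$$\WF_x(\theta)=\bigcap_{B\ni x}E(\theta,B)_\infty .$$

Our manifolds carry Haar measures, which in any analytic chart are locally constant multiples of the additive Haar measure. For an analytic submersion $\phi$, integration along the fibres maps test functions to test functions. Its transpose is the \emph{pull-back} $\phi^*$ on distributions. It is compatible with composition, and on locally integrable functions it is $F\mapsto F\circ\phi$.

\subsection{Behaviour under submersions}

\begin{lem}\label{lem:wf}
For an analytic submersion $\phi$ between open subsets of vector spaces,
$$\WF_x(\phi^*\theta)=d\phi_x^*\,\WF_{\phi(x)}(\theta).$$
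In particular, wave front sets are defined on analytic manifolds, as subsets of the cotangent spaces, and the same formula holds there.
\end{lem}

\begin{proof}
For a linear projection $V_1\times V_2\to V_2$, the set $E(\phi^*\theta,B_1\times B_2)$ is the product of a non-empty bounded set with $E(\theta,B_2)$, and the formula follows. Locally, every submersion is an analytic isomorphism followed by such a projection. So let $\phi$ be an isomorphism. By symmetry it suffices to prove the inclusion $\supset$.

Put $\theta'=\phi^*\theta$. Let $\eta\in\WF_{\phi(x)}(\theta)$, and let $B\ni x$ be compact and open. Let $B'\subset B$ be a ball around $x$ on which $\phi$ is given by a power series and $|\det d\phi|$ is constant. Write $\eta=\lim t_j\eta_j$ with $t_j\to0$ and $\eta_j\in E(\theta,\phi(B'))$. Then $\theta'\bigl(\one_{B'}\cdot\Lambda_{\eta_j}\circ\phi\bigr)\ne0$. For large $j$, cut $B'$ into balls of radius $r_j\asymp|t_j|^{2/3}$. One of them, $B_j$, satisfies $\theta'\bigl(\one_{B_j}\cdot\Lambda_{\eta_j}\circ\phi\bigr)\ne0$.

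Choose $x_j\in B_j$ and put $\xi_j=d\phi_{x_j}^*\eta_j$. On $B_j$, the function $\eta_j\circ\phi-\xi_j$ is constant up to an error $O(\|\eta_j\|r_j^2)=O(|t_j|^{1/3})$. For large $j$ this error lies in the kernel of $\Lambda$, so $\xi_j\in E(\theta',B_j)$. By \eqref{eq:loc}, the point $\xi_j$ is within $O(|t_j|^{-2/3})$ of $E(\theta',B)$. Multiply by $t_j$, and pass to a subsequence along which $x_j$ converges to some $x'\in B'$. We get $d\phi_{x'}^*\eta\in E(\theta',B)_\infty$. This cone is closed and $B'$ can be taken arbitrarily small, so it contains $d\phi_x^*\eta$. As $B$ was arbitrary, $d\phi_x^*\eta\in\WF_x(\theta')$.
\end{proof}

\end{document}
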